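# Exterior products of metric derivations

Claude

*Autonomous unpublished manuscript*

*Key words and phrases:* decomposability bundle, derivation, exterior derivative, flat chain, Jacobian, Lipschitz algebra, metric current, quasiconvexity.

> Weaver associated to every metric measure space a module of measurable 1-forms and a weak\*-continuous exterior derivative. We extend the continuity to all degrees. For an arbitrary $\sigma$-finite measure on $\mathbf R^n$, on separable Hilbert space, or on $L^p$ with $1<p\le2$, the form $df_1\wedge\dots\wedge df_k$ depends jointly weak\*-continuously on the Lipschitz functions $f_i$. More generally, Morrey's lower semicontinuity theorem holds for all such measures. Both statements fail in $\ell^p$ for every $2<p<\infty$. As a consequence we determine the Ambrosio–Kirchheim currents in $\mathbf R^n$: they are the currents of finite mass which are tangent to the decomposability bundle.

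## 1. Introduction.

Let $M$ be a metric space with a $\sigma$-finite Borel measure $\mu$. In [22] Weaver defined the module $\mathcal X(M)$ of measurable vector fields to be the set of bounded weak\*-continuous derivations $\delta:\mathrm{Lip}(M)\to L^\infty(M)$. Its dual $\Omega(M)$ is the module of 1-forms, and the exterior derivative is given by $(df)(\delta)=\delta f$. His main theorem ([22], Theorem 23) says that $d$ is weak\*-continuous and is universal among weak\*-continuous derivations.

We consider the corresponding statement in degree $k$. It concerns the forms
$$(df_1\wedge\dots\wedge df_k)(\delta_1,\dots,\delta_k)=\det(\delta_jf_i).$$
These are continuous in each $f_i$ separately, and the question is whether they are jointly continuous. For Lebesgue measure this is the weak continuity of the Jacobian, which is proved by integrating by parts and commuting partial derivatives. Neither step is available for a general measure, and in the Heisenberg group the conclusion is false [23].

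Our main result (Theorem 8) is that the conclusion holds for every measure on $L^p$, $1<p\le 2$, and so for every measure on $\mathbf R^n$ or on separable Hilbert space. In fact
$$f\mapsto\int Q(\delta_1f,\dots,\delta_kf)\,d\mu$$
is weak\* sequentially lower semicontinuous whenever $\mu$ is finite and $Q$ is quasiconvex. No doubling, density, rectifiability or commutation hypothesis is made. Among the exponents $1<p<\infty$ the range is exact (Theorem 12).

In $\mathbf R^n$ this gives Weaver's theorem, including the universal property, in every degree (Theorem 10). It also characterizes metric currents. A compactly supported classical current of finite mass is a metric current if and only if all of its one-dimensional contractions are flat chains (Theorem 11).

### A. Earlier work

For a measure on $\mathbf R^n$, the module $\mathcal X(M)$ consists of the bounded sections of the decomposability bundle $V(\mu,\cdot)$ of Alberti and Marchese ([2], [4], [21]). Joint continuity is the central axiom in Ambrosio and Kirchheim's definition of a metric current [6]. They conjectured that the compactly supported metric currents in $\mathbf R^n$ are the flat chains of finite mass. This was proved for $k=1$ by Schioppa [21] and for $k=n$ by De Philippis and Rindler [14].

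In the other degrees there has been a gap. For $\tau\mu$ to be a metric current it is necessary that $\tau\in\Lambda_kV(\mu,\cdot)$, and it is sufficient that $\tau\mu$ be flat; see [21] and Alberti, Bate and Marchese [2]. Alberti, Bellettini, Marchese and Takáč [3] have recently disproved the conjecture for $2\le k<n$, so the sufficient condition is not necessary. They verify joint continuity for their example by an almost-orthogonality argument adapted to its construction. Bouafia and De Pauw [12] express the difference between the two classes as that between injective and projective tensor products of Lipschitz-free spaces. We close the gap by showing that the necessary condition is always sufficient.

For Lebesgue measure and partial derivatives, Theorem 8 is Morrey's theorem [18].

### B. Plan of the paper and sources

Section 2 is the core of the paper. It proves an inequality for $k$ permutations of a finite set, which need not commute. The proof passes repeatedly to a coarser scale, and the error caused by noncommutativity is paid for by a drop in energy. In section 3 we approximate derivations by permutations and deduce the main theorem. Section 4 treats forms and currents, and section 5 gives the counterexample for $p>2$. A reader interested only in $\mathbf R^n$ or Hilbert space may omit section 2.C.

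Several ingredients come from elsewhere. Ergodic theorems for cocycles in uniformly convex spaces were used by Austin, Naor and Tessera [8] to study embeddings of the Heisenberg group. Comparing a measure with its translates is the idea of Marchese and Merlo's proof of the case $k=1$ [17], and transport duality is used for that case in [7] and [11]. Lemma 6 combines Zhang's truncation lemma [19] with a regularity argument of the kind found in [9]. The estimates of section 2.C are variants of those for shifted $N$-functions [15]. The example in section 5, like that of [3], alternately tilts and separates sheets.

## 2. A discrete inequality.

### A. Definitions

Fix integers $k,m\ge1$ and an exponent $1<p\le2$. In this section $Y$ is any real space $L^p(\Sigma)$, and $C$ denotes constants which depend only on $k,m,p$. Matrices carry the Euclidean norm.

**Definition 1.** A continuous function $Q:\mathbf R^{m\times k}\to\mathbf R$ is *quasiconvex* if
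$$\int_D\big(Q(B+\nabla\psi)-Q(B)\big)\ge0$$
for every matrix $B$, every cube $D\subset\mathbf R^k$, and every Lipschitz map $\psi:D\to\mathbf R^m$ which vanishes on $\partial D$. ∎

**Definition 2.** A *system* consists of a finite set $Z$, permutations $T_1,\dots,T_k$ of $Z$, and a *field* $u=(u_1,\dots,u_k)$. The *columns* $u_i=(A_i,P_i)$ are functions from $Z$ into $\mathbf R^m\oplus Y$. We call $A=(A_1,\dots,A_k)$ the *matrix part* of $u$.

Write $\mathbf E$ for the mean over $Z$. Let $\bar u=(\sum P_i^2)^{1/2}$, a function on $Z\times\Sigma$, and let $\hat u$ be its $L^p(\Sigma)$ norm, a function on $Z$. Put
$$\|u\|^2=\mathbf E\big(|A|^2+\hat u^2\big).$$
A single column, or a part of one, is normed by filling in zeros. ∎

Since $L^p(\Sigma;\mathbf R^k)$ is isometric to a subspace of an $L^p$ space, any two fields satisfy [10]
$$\|y+z\|^2+\|y-z\|^2\ge2\|y\|^2+2(p-1)\|z\|^2.\tag{1}$$
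Let $J(y)$ be the derivative of $\|\cdot\|^2$ at $y$. It follows from (1) that
$$\Gamma(y,y'):=\|y'\|^2-\|y\|^2-J(y)(y'-y)\ge C^{-1}\|y'-y\|^2.\tag{2}$$

A *word* is an element $w$ of the free group on $a_1,\dots,a_k$. Its length is $|w|$, and $[w]\in\mathbf Z^k$ is its image under the homomorphism $a_i\mapsto e_i$. It is a *loop* if $[w]=0$. Let $U$ be the isometric representation of the free group given by $U_{a_i}z=z\circ T_i$. Define the sum of a field along a word by
$$I_{a_i}u=u_i,\qquad I_{ww'}u=I_wu+U_wI_{w'}u.$$
For any field $y$ write $y[w]=\sum[w]_iy_i$. Expanding $w$ letter by letter gives
$$I_wu-y[w]=\text{a sum of }|w|\text{ terms }\pm(U_gu_i-y_i)\text{ with }|g|\le|w|.\tag{3}$$

**Definition 3.** A system is *$\kappa$-admissible* if $\|I_wA\|\le\kappa\|I_wP\|$ for every loop $w$. It is *exact* if there is $f:Z\to\mathbf R^m$ with $A_i=f\circ T_i-f$ for all $i$.

Let $K\ge2$ be an integer and let $w_1,\dots,w_k$ be words with $[w_i]=Ke_i$. The associated *renormalization* is the system on $Z$ defined by
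$$U'_{a_i}=U_{w_i},\qquad u_i'=K^{-1}I_{w_i}u.\qquad∎$$

The substitution $a_i\mapsto w_i$ takes loops to loops, so renormalization preserves $\kappa$-admissibility. It also preserves exactness, with $f$ replaced by $f/K$.

### B. Renormalization

Given $Q$ and constants $\eta,\Lambda>0$, define the energy of a system to be
$$\Phi=\mathbf E\,Q(A)+\eta\|u\|^2+\Lambda\omega^2,\qquad\text{where }\omega=\max_i\|U_{a_i}u-u\|.$$

**Lemma 4.** *For every $\eta\in(0,1]$ there exist $\kappa,\Lambda>0$, depending only on $\eta,k,m,p$, with the following property. If $Q$ is quasiconvex and $DQ$ is 1-Lipschitz, then every $\kappa$-admissible system has a renormalization with $\Phi'\le\Phi$.*

*Proof.* Let $\Lambda=C_1^2/2\eta$, where $C_1=C_1(k,m,p)$ is the constant in (11) below, and suppose that no $\kappa$ works. For each integer $\nu\ge2$ choose $Q$ and a system which violate the conclusion with $\kappa=4^{-\nu^2}$. Put $\beta=1/\nu$ and $\theta=2^{-\nu^2}$. Thus
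$$\beta\to0,\qquad\theta^\beta\to0,\qquad\kappa/\theta\to0.$$

We suppress the index $\nu$ and fix a free ultrafilter on the indices. Limits and the symbols $o$ and $O$ refer to this ultrafilter, and inequalities are asserted for almost all $\nu$. We have $\omega>0$, since otherwise the words $a_i^2$ would leave $\Phi$ unchanged.

*Step 1: choice of a scale.* Let $\mathcal C_n$ be the convex hull of $\{U_wu:|w|\le n\}$ and let $v^{(n)}$ be its element of least norm. By minimality,
$$\Gamma(v^{(n)},y)\le\|y\|^2-\|v^{(n)}\|^2\qquad(y\in\mathcal C_n).\tag{4}$$
The numbers $d(n)=\|u\|^2-\|v^{(n)}\|^2$, $n\ge1$, are positive and bounded. So some $t\ge1$ maximizes $n^{-\beta}d(n)$. Put $v=v^{(t)}$ and $\sigma^2=d(t)$, and let $B$ be the matrix part of $v$. Then
$$\|u\|^2=\|v\|^2+\sigma^2,\qquad d(n)\le(n/t)^\beta\sigma^2\quad\text{for all }n\ge1.$$
Apply (2) and (4) to $u,U_wu\in\mathcal C_{|w|}$ and to $v,U_wv\in\mathcal C_{t+|w|}$. For every word $w$ this gives
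$$\|U_wu-u\|^2\le C(|w|/t)^\beta\sigma^2,\qquad\|U_wv-v\|^2\le C\big((1+|w|/t)^\beta-1\big)\sigma^2.\tag{5}$$
Likewise $\|u-v\|\le C\sigma$.

Call a word *short* if its length is $O(t)$. All estimates for short words will be uniform over $|w|\le Rt$ for each fixed $R$, with $C$ independent of $R$. By (3) and (5), short words satisfy
$$\|U_wv-v\|=o(\sigma),\qquad\|U_wu-v\|\le C\sigma,\qquad\|I_wu-v[w]\|\le C|w|\sigma.\tag{6}$$

*Step 2: linear terms.* Call a field $y$ a *combination* if each column of $y-u$ is a linear combination of terms $(U_w-1)u_j$, with $w$ short and with the absolute values of the coefficients having sum $O(1)$. The fields $u$ and $v$ are combinations. By (3), so is $u'$ for any renormalization by short words with $K\ge t$. We claim that a combination $y$ with matrix part $A^y$ satisfies
$$\mathbf E\,DQ(B)\cdot(A^y-B)=o(\sigma^2).\tag{7}$$

For a bounded functional $\phi$ and a column $z$, the sequence $q(n)=\phi((U_w^n-1)z)$ is bounded, and $q(2n)-2q(n)=\phi((U_w^n-1)^2z)$. Telescoping $2^{-l}q(2^l)$ gives
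$$|\phi((U_w-1)z)|\le\sum_{l\ge0}2^{-l-1}\big|\phi\big((U_w^{2^l}-1)^2z\big)\big|.\tag{8}$$
Let $\phi$ be the inner product with a column of $DQ(B)$, let $z=A_j$, and let $|w|\le Rt$. Move one factor $U_w^n-1$ onto $DQ(B)$ by taking adjoints. Since $DQ$ is 1-Lipschitz, (5) gives
$$|\phi((U_w^n-1)^2z)|\le C\big((1+nR)^\beta-1\big)^{1/2}(nR)^{\beta/2}\sigma^2.$$
This is $o(\sigma^2)$ for fixed $n$, and it is always at most $C(1+nR)^{1/2}\sigma^2$. So the right side of (8) is $o(\sigma^2)$. As $y-v=(y-u)-(v-u)$, this proves (7).

When $p=2$ we have $J(v)=2\langle v,\cdot\rangle$, and the same argument gives $J(v)(y-v)=o(\sigma^2)$.

*Step 3: averaging words.* We use an auxiliary norm $\|\cdot\|_*$ on columns, extended to fields by taking the maximum over the columns. It has three properties.

(a). The norm $\|\cdot\|_*$ on columns is uniformly convex, with a modulus independent of $\nu$, and $\|z\|\le\sigma\|z\|_*$.

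(b). $\|u-v\|_*\le C$. For short $w$ we have $\|U_wz\|_*\le C\|z\|_*$ and $\|U_wv-v\|_*=o(1)$.

(c). If $y$ is a combination and $\|y-v\|_*\le\epsilon\le1$, then $\|y\|^2\le\|v\|^2+C\epsilon\sigma^2+o(\sigma^2)$.

For $p=2$ take $\|z\|_*=\|z\|/\sigma$; the properties follow from steps 1 and 2. For $p<2$ the norm is constructed in section 2.C.

Fix $\gamma\in(0,1/2)$. We claim that there is a renormalization by short words $w_i$, with $2t\le K=O(t)$, such that
$$\|u'-v\|\le\gamma\sigma,\qquad\|u'\|^2\le\|v\|^2+\gamma\sigma^2.\tag{9}$$

Let $X$ be the ultraproduct of the spaces of columns with the norms $\|\cdot\|_*$. It is uniformly convex, hence reflexive, and therefore its dual is the ultraproduct of the duals [16]. Let $G$ be the group of sequences of short words. By (b) it acts on $X$ by operators of norm at most $C$. Put $r=u-v$, and for $g\in G$ let $c(g)\in X$ be the class of $t^{-1}I_gr$. Then
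$$c(gg')=c(g)+U_gc(g').$$

Every $G$-invariant functional $\phi$ annihilates every $c(g)$. Indeed, $\max_{|w|\le Rt}\|\phi\circ U_w-\phi\|\to0$ for each $R$, because the maximizing words form an element of $G$. Writing $v=\sum\lambda_wU_wu$ as a convex combination with $|w|\le t$, we have
$$r_j=\sum\lambda_w(1-U_w)r_j+\sum\lambda_w(1-U_w)v_j.$$
The last sum is $o(1)$ in $\|\cdot\|_*$, so $\phi(r_j)\to0$. Hence $\phi(U_wr_j)\to0$ uniformly over short words, and $\phi(c(g))=0$.

Now fix $i$ and let $a=a_i^t\in G$. By the mean ergodic theorem, $c(a^L)/L$ converges as $L\to\infty$ to some $x\in X$. This limit is also annihilated by the invariant functionals.

The closed convex hull of the orbit of $x$ contains $0$. To see this, use the Ryll-Nardzewski theorem to find a fixed point $x_0$ in the hull. For any functional $\phi$, the closed convex hull of the orbit of $\phi$ likewise contains an invariant functional $\phi_0$. Then $\phi(x_0)=\phi_0(x_0)=\phi_0(x)=0$, so $x_0=0$.

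For fixed $g\in G$ the cocycle identity gives $c(ga^Lg^{-1})/L\to U_gx$. So, given $\epsilon>0$, there is a finitely valued random element $g$ of $G$ such that the expectation of $c(ga^Lg^{-1})$ has norm at most $\epsilon L$ for all large $L$. Fix one $L\ge2$ which works for every $i$. Let $h_1,\dots,h_N$ be independent copies of $ga^Lg^{-1}$. Then
$$c(h_1\cdots h_N)=\sum_{l=1}^NU_{h_1\cdots h_{l-1}}c(h_l).$$

The conditional expectations of the terms contribute at most $C\epsilon LN$. What remains is a martingale whose increments are bounded independently of $N$. Its expected norm, divided by $N$, tends to zero as $N\to\infty$. This follows from orthogonality if $X$ is a Hilbert space, and in general from the fact that a uniformly convex space has martingale type greater than one [20].

So for one large $N$ and each $i$, some value $w_i$ of $h_1\cdots h_N$ satisfies $\|c(w_i)\|\le C\epsilon LN$. We have $[w_i]=Ke_i$ with $K=LNt$, and
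$$u_i'-v_i=K^{-1}I_{w_i}r+K^{-1}\big(I_{w_i}v-v[w_i]\big).$$
The last term is $o(1)$ in $\|\cdot\|_*$ by (3) and (b). Thus $\|u'-v\|_*\le C\epsilon$. For small $\epsilon$, (9) now follows from (a) and (c).

*Step 4: use of quasiconvexity.* Let $s=\lceil\theta t\rceil$. If $|w|\le2ks$ then
$$\|U_wu-u\|\le C\omega+o(\sigma).$$
This is the triangle inequality when $s=1$, and otherwise it follows from (5) because $s\le2\theta t$. Note also that $\omega\le C\sigma$ by (5).

If $w$ and $w'$ are short and $[w]=[w']$, then admissibility and (6) give
$$\|I_wA-I_{w'}A\|=\|I_{w'^{-1}w}A\|\le\kappa\|I_{w'^{-1}w}P\|\le\kappa\,O(t)\,\sigma=o(s\sigma).\tag{10}$$

Choose a multiple $\ell$ of $s$ with $K/\gamma\le\ell\le2K/\gamma$, and let $D=[0,\ell]^k$. For $y\in\mathbf Z^k$ write $a^y=a_1^{y_1}\cdots a_k^{y_k}$. Define
$$\psi(y)=I_{a^y}A-By\qquad(y\in D\cap s\mathbf Z^k).$$
Each $\psi(y)$ is a function from $Z$ into $\mathbf R^m$. Extend $\psi$ affinely over the simplices of the standard triangulation of each cell of the grid. In this triangulation every simplex has an edge parallel to each coordinate axis.

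Write a grid point as $y=Kq+y'$ with $0\le y_i'<K$. By (10) we may replace $a^y$ by $w_1^{q_1}\cdots w_k^{q_k}a^{y'}$, with error $o(s\sigma)$. By (6) and (9), each factor $w_i$ contributes $KB_i$ with error at most $K(\gamma+o(1))\sigma$. The last factor contributes $By'$ with error at most $CK\sigma$. Hence
$$\|\psi(x)\|\le C\gamma\ell\sigma\qquad(x\in D).$$

Next let $x$ lie in the interior of a simplex of the cell with lowest corner $y$. Then $\partial_i\psi(x)$ is the difference quotient of $\psi$ from $y+y'$ to $y+y'+se_i$, for some $y'\in\{0,s\}^k$. Use (10) with the words $a^ya^{y'}$ and $a^ya^{y'}a_i^s$. Up to an error $o(\sigma)$, the quotient equals
$$U_{a^y}\Big(s^{-1}\sum_{l=0}^{s-1}U_{a^{y'}a_i^l}A_i\Big)-B_i.$$
Therefore
$$\|\nabla\psi(x)-U_{a^y}(A-B)\|\le C\omega+o(\sigma),$$
and in particular $\|\nabla\psi(x)\|\le C\sigma$.

For matrices $F,H$ let $\mathcal R(F,H)=Q(F+H)-Q(F)-DQ(F)\cdot H$. Then $|\mathcal R(F,H)|\le|H|^2$ and
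$$|\mathcal R(F,H)-\mathcal R(F',H')|\le2(|H|+|H'|)(|F-F'|+|H-H'|).$$
Compare the pair $(B,\nabla\psi(x))$ with $U_{a^y}(B,A-B)$, and use the invariance of $\mathbf E$. Uniformly in $x$ we get
$$\mathbf E\,\mathcal R(B,\nabla\psi(x))\le\mathbf E\,\mathcal R(B,A-B)+C\sigma\omega+o(\sigma^2).$$

Let $\chi(x)=\min(1,\mathrm{dist}(x,\partial D)/\gamma\ell)$. Then $\|\nabla(\chi\psi)(x)\|\le C\sigma$, and $\chi=1$ except on a fraction at most $2k\gamma$ of $D$. At each point of $Z$, quasiconvexity gives $\int_D\mathcal R(B,\nabla(\chi\psi))\ge0$. Averaging over $Z$ and $D$, we obtain
$$0\le\mathbf E\,\mathcal R(B,A-B)+C\sigma\omega+C\gamma\sigma^2.$$
Together with (7), applied to $y=u$, this yields
$$\mathbf E\,Q(B)\le\mathbf E\,Q(A)+C_1\sigma\omega+C\gamma\sigma^2.\tag{11}$$

*Step 5: conclusion.* By (7) and (9),
$$\mathbf E\,Q(A')\le\mathbf E\,Q(B)+\gamma^2\sigma^2+o(\sigma^2),\qquad\|u'\|^2\le\|u\|^2-(1-\gamma)\sigma^2.$$
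By (6) and (9), $\omega'\le2\gamma\sigma+o(\sigma)$. Adding these estimates to (11) gives
$$\Phi'-\Phi\le-\eta\sigma^2+C_1\sigma\omega-\Lambda\omega^2+C(1+\Lambda)\gamma\sigma^2\le\big(-\eta/2+C(1+\Lambda)\gamma\big)\sigma^2.$$
This is negative if $\gamma$ was chosen small enough, which contradicts the choice of the systems. ∎

**Theorem 5.** *Let $\eta,\kappa,\Lambda$ and $Q$ be as in Lemma 4. Then every exact $\kappa$-admissible system satisfies*
$$Q(0)\le\mathbf E\,Q(A)+\eta\|u\|^2+\Lambda\omega^2.$$

*Proof.* Apply Lemma 4 repeatedly. After $n$ steps the matrix part $A^{(n)}$ satisfies $\mathbf E\,Q(A^{(n)})\le\Phi$. By exactness its columns are bounded by $2^{1-n}\max|f|$. Let $n\to\infty$. ∎

### C. The auxiliary norm for $p<2$

It remains to construct the norm used in step 3. Let $\varphi(x,y)=y^2(x+y)^{p-2}$ for $x,y\ge0$, with $\varphi(0,0)=0$. This function is increasing in $y$, and it satisfies $\varphi\le y^p$ and $\varphi_{yy}\ge(p-1)(x+y)^{p-2}$. For fields $a$ and $z$ put
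$$H_a(z)=\|z\|^2+\mathbf E\Big(\hat a^{2-p}\int_\Sigma\varphi(\bar a,\bar z)\Big).$$
Then $H_a$ is convex and even, and
$$\lambda^2H_a(z)\le H_a(\lambda z)\le\lambda^pH_a(z)\qquad(0\le\lambda\le1).\tag{12}$$
In particular $H_a(z+z')\le2H_a(z)+2H_a(z')$. We need two further estimates:
$$C^{-1}H_a(z)\le\Gamma(a,a+z)\le CH_a(z),\tag{13}$$
$$H_b(z)\le C\big(H_a(z)+H_a(b-a)\big).\tag{14}$$

For (13), fix a point of $Z$ and write $x=\hat a$ and $x'=\widehat{a+z}$. The contribution of the $Y$-parts to $\Gamma$ is
$$\tfrac2p\,x^{2-p}\int_\Sigma\varrho\;+\;\Big[x'^2-x^2-\tfrac2p\,x^{2-p}(x'^p-x^p)\Big].$$
Here $\varrho$ is the first-order Taylor remainder of $|\cdot|^p$ on $\mathbf R^k$, which is comparable to $\varphi(\bar a,\bar z)$. The bracket is nonnegative by convexity of the power $2/p$. As a function of $x'$ it vanishes to first order at $x$ and has second derivative at most $2$, so it is at most $(x'-x)^2\le\hat z^2$. Together with (2) this proves (13).

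For (14), put $e=\overline{b-a}$. We have
$$\varphi(\bar b,y)\le C\big(\varphi(\bar a,y)+\varphi(\bar a,e)\big).$$
This is clear if $e\le\bar a/2$. Otherwise use $\varphi(\bar b,y)\le y^p$. The latter is at most $C\varphi(\bar a,y)$ if $y\ge\bar a$, and at most $\bar a^p\le C\varphi(\bar a,e)$ if not. This settles the points of $Z$ where $\hat b\le2\hat a$. At the other points $\hat b\le2\,\widehat{b-a}$, and the term to be estimated is at most $\hat b^{2-p}\hat z^p\le\hat b^2+\hat z^2$. So (14) holds.

In the notation of Lemma 4, define
$$\|z\|_*=\inf\{\lambda>0:H_v(z/\lambda)\le\sigma^2\}.$$
By (12), $H_v(z)/\sigma^2$ lies between $\|z\|_*^p$ and $\|z\|_*^2$.

*Proof of (a).* Clearly $\|z\|\le\sigma\|z\|_*$. Let $y,z$ be columns and let $0<\epsilon\le1$. By (1) and the bound on $\varphi_{yy}$,
$$H_v(y+z)+H_v(y-z)-2H_v(y)\ge C^{-1}\Big(\|z\|^2+\mathbf E\,\hat v^{2-p}\!\int\bar z^2(\bar v+\bar y+\bar z)^{p-2}\Big).$$
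Where $\bar z\ge\epsilon\bar y$ the integrand is at least $\epsilon\varphi(\bar v,\bar z)/2$. Elsewhere $\varphi(\bar v,\bar z)\le\epsilon^p\varphi(\bar v,\bar y)$. So the right side is at least $C^{-1}\epsilon(H_v(z)-\epsilon^pH_v(y))$.

Suppose $\|y\pm z\|_*\le1$ and $\|z\|_*\ge\alpha>0$. Taking $\epsilon^p=\alpha^2/2$, we find that $\|y\|_*^2\le H_v(y)/\sigma^2\le1-C^{-1}\epsilon\alpha^2$.

*Proof of (b).* Let $w$ be any word and put $n=t+|w|$. Apply (4) and (13) to $v$, $U_wv$ and $U_wu$, and then use (14) with $a=v^{(n)}$ and $b=v$. This gives
$$H_v(U_wv-v)\le C(d(n)-d(t)),\qquad H_v(U_wu-v)\le Cd(n).\tag{15}$$
Hence $\|u-v\|_*\le C$, and $\|U_wv-v\|_*=o(1)$ for short $w$. For short $w$, (14) and (15) also give
$$H_v(U_wz)=H_{U_w^{-1}v}(z)\le CH_v(z)+o(\sigma^2),$$
which bounds the operator norm of $U_w$.

*Proof of (c).* By (12) and (13), $\Gamma(v,y)\le C\epsilon^p\sigma^2$. So we need only show that $J(v)(y-v)=o(\sigma^2)$. We follow step 2, using (8) with $\phi=J(v)$.

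Let $|w|\le Rt$ and $n\ge1$. Put $b=U_w^{-n}v$ and $N=t+n|w|$, and let $z$ be $(U_w^n-1)u_j$ placed in any one column. The term to be estimated is
$$J(v)((U_w^n-1)z)=(J(b)-J(v))(z).$$
For every field $z'$,
$$(J(b)-J(v))(z')=\Gamma(v,v+z')-\Gamma(b,v+z')+\Gamma(b,v)\le\Gamma(v,v+z')+\Gamma(v,U_w^nv).$$
Take $z'=\pm\lambda z$ with $0<\lambda\le1$. By (12), (13) and (15),
$$|(J(b)-J(v))(z)|\le C\lambda^{p-1}d(N)+C\lambda^{-1}(d(N)-d(t)).$$
Since $\lambda$ is arbitrary, this is $o(\sigma^2)$ for fixed $n$. Taking $\lambda=1$ shows that it is always at most $C(1+nR)^{1/2}\sigma^2$. So the series in (8) is again $o(\sigma^2)$. ∎

## 3. Lower semicontinuity.

### A. Preliminaries

Let $Y=L^p[0,1]$ with $1<p\le2$, and write $|\cdot|$ for its norm. Let $\mu$ be a $\sigma$-finite Borel measure on $Y$ with support $M$. Only the measure class matters, so we assume that $\mu$ is finite. $\mathrm{Lip}(M)$ is the algebra of bounded Lipschitz functions on $M$, and $L(f)$ is the Lipschitz number of $f$. A sequence converges weak\* in $\mathrm{Lip}(M)$ if it is bounded in norm and converges pointwise.

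Every $\delta\in\mathcal X(M)$ is local: if $f=g$ on a Borel set then $\delta f=\delta g$ almost everywhere on that set ([22], Lemma 27). It follows that $|\delta f|\le\|\delta\|L(f)$. It also follows that $\delta$ extends to unbounded Lipschitz functions.

Since $Y$ is separable and reflexive, there is a Borel map $\tau:M\to Y$ with $|\tau|\le\|\delta\|$ such that $\delta\phi=\phi(\tau)$ for each $\phi\in Y'$. Call a function *cylindrical* if it has the form $g_0(\phi_1,\dots,\phi_n)$, where $\phi_j\in Y'$ and $g_0$ is smooth and bounded with bounded first and second derivatives. For cylindrical $g$ we have $\delta g=Dg(\tau)$. This follows from the derivation identity and locality, by approximating $g_0$ with polynomials in $C^1$ on compact sets.

Fix $\delta_1,\dots,\delta_k\in\mathcal X(M)$ of norm at most one, with vector fields $\tau_i$. For $f\in\mathrm{Lip}(M)^m$, let $\delta f$ be the matrix with columns $\delta_if$.

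Every $g\in\mathrm{Lip}(M)$ is a pointwise limit of cylindrical functions $g_n$ such that $L(g_n)\le L(g)$, $\|g_n\|_\infty\le\|g\|_\infty$, and $\delta_ig_n\to\delta_ig$ in $L^2(\mu)$. To obtain them, extend $g$ to $Y$, compose it with finite rank contractions which converge strongly to the identity, and mollify. Then pass to convex combinations by Mazur's lemma. If $g$ is given on all of $Y$, the convergence is pointwise on $Y$.

The next lemma supplies integrands to which Theorem 5 applies.

**Lemma 6.** *Let $Q$ be quasiconvex and let $R,\eta>0$. There is a quasiconvex function $\tilde Q$ with Lipschitz gradient such that $\tilde Q(B)\le Q(B)$ for $|B|\le R$ and $\tilde Q(0)\ge Q(0)-\eta$.*

*Proof.* Let $D$ be the unit cube, and for $\lambda\ge1$ put
$$G_\lambda(B)=\min_{|B'|\le R}\big(Q(B')+\lambda|B-B'|^2\big),\qquad Q_\lambda(B)=\inf_\psi\int_DG_\lambda(B+\nabla\psi).$$
The infimum is over Lipschitz maps which vanish off $D$. By Dacorogna's formula ([13], Theorem 6.9), $Q_\lambda$ is the quasiconvex envelope of $G_\lambda$. Also $Q_\lambda\le G_\lambda\le Q$ on the ball of radius $R$.

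The function $G_\lambda-\lambda|\cdot|^2$ is concave, and hence so is $Q_\lambda-\lambda|\cdot|^2$. Being quasiconvex, $Q_\lambda$ is convex in each matrix entry. So the Hessian $S$ of any mollification of $Q_\lambda$ satisfies $S\le2\lambda I$ and has nonnegative diagonal. Thus $2\lambda I-S$ is positive with trace at most $2\lambda mk$, and $DQ_\lambda$ is Lipschitz.

It remains to show that $Q_\lambda(0)\to Q(0)$ as $\lambda\to\infty$. Choose $\psi_\lambda$ within $1/\lambda$ of the infimum at $B=0$. Let $B_\lambda(x)$ be a measurable choice of minimizer for $G_\lambda(\nabla\psi_\lambda(x))$. Then $\int_D|\nabla\psi_\lambda-B_\lambda|^2=O(1/\lambda)$, so
$$\int(|\nabla\psi_\lambda|-R)_+\to0.$$
Under this condition Zhang's lemma (see [19]) provides uniformly Lipschitz maps $\psi_\lambda'$ on $\mathbf R^k$ such that the measure of $\{\psi_\lambda'\ne\psi_\lambda\}$ tends to zero. In particular $\psi_\lambda'\to0$ uniformly off $D$.

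Let $\chi$ be a smooth cutoff which equals one on $D$ and is supported in a larger cube $D'$. The gradients $\nabla(\chi\psi'_\lambda)$ are uniformly bounded, and $\nabla(\chi\psi_\lambda')-B_\lambda1_D\to0$ in measure. Therefore
$$0\le\int_{D'}\big(Q(\nabla(\chi\psi_\lambda'))-Q(0)\big)=\int_DQ(B_\lambda)-Q(0)+o(1)\le Q_\lambda(0)-Q(0)+o(1).$$
Take $\tilde Q=Q_\lambda$ for large $\lambda$. ∎

### B. The main theorem

We first work on a set where the vector fields are nearly constant. Write $\mu_S$ for the normalized restriction of $\mu$ to $S$.

**Lemma 7.** *Let $Q$ be quasiconvex with Lipschitz gradient and let $L,\eta>0$. There exists $\epsilon>0$ with the following property. Suppose $S\subset M$ is compact, $\mu(S)>0$, and $|\tau_i-b_i|\le\epsilon$ on $S$ for some $b_1,\dots,b_k\in Y$. If $g_n\to0$ weak\* in $\mathrm{Lip}(M)^m$ and the components of each $g_n$ have Lipschitz number at most $L$, then*
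$$\liminf_n\int Q(\delta g_n)\,d\mu_S\ge Q(0)-\eta.$$

*Proof.* We may assume that $DQ$ is 1-Lipschitz. In this proof $C$ depends only on $k,m,p,L$ and $Q$. Fix $\eta'\in(0,1]$, let $\kappa$ and $\Lambda$ correspond to it in Theorem 5, and let $C'$ denote constants which may also depend on $\eta'$. Take $\epsilon\le1$, so that $|b_i|\le2$.

*Step 1: comparison with translates.* By weak\*-continuity there is $\rho>0$ such that $|\int\delta_i\psi\,d\mu_S|\le\epsilon$ whenever $L(\psi)\le1$ and $|\psi|\le\rho$. If such a $\psi$ is cylindrical, then $|\int D\psi(b_i)\,d\mu_S|\le2\epsilon$. The same holds for all translates of $\psi$. Integrating, we obtain
$$\Big|\int\big(\psi(x+hb_i)-\psi(x)\big)\,d\mu_S(x)\Big|\le2\epsilon h\qquad(h>0).$$
By approximation this is true for every $\psi$ on $Y$ with the same bounds.

Let $d_\rho(x,y)=\min(|x-y|,\rho)$. By Kantorovich–Rubinstein duality, the transport distance for the cost $d_\rho$ between $\mu_S$ and its translate by $hb_i$ is at most $2\epsilon h$.

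For large $n$ the components of $g_n$ are bounded by $L\rho$ on $S$. We may truncate them, by locality, and then approximate by cylindrical functions. So it suffices to prove
$$\int Q(\delta g)\,d\mu_S\ge Q(0)-\eta$$
for a fixed cylindrical map $g$ whose components are $L$-Lipschitz and bounded by $L\rho$. These components are $2L$-Lipschitz for $d_\rho$. Let $F(x)$ be the matrix with columns $Dg(x)b_i$. Then $|F-\delta g|\le C\epsilon$ almost everywhere on $S$.

*Step 2: a finite graph.* Let $0<h<\rho$; below, $o(1)$ refers to $h\to0$. Choose points $x_1,\dots,x_N\in S$, not necessarily distinct, whose empirical measure is within $\epsilon h/2$ of $\mu_S$ in transport distance. Arrange also that the mean of $Q(F(x_z))$ is within $\epsilon$ of $\int Q(F)\,d\mu_S$.

By Birkhoff's theorem on doubly stochastic matrices, there are permutations $\pi_i$ of $\{1,\dots,N\}$ such that the numbers
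$$r(z,i)=h^{-1}d_\rho(x_z+hb_i,\,x_{\pi_iz})$$
have mean at most $3\epsilon$ for each $i$. Draw an edge of color $i$ from $z$ to $\pi_iz$.

We give each edge a displacement in the $L^p$ space $Y\oplus_p\ell^p_{kN}$. If $hr<\rho$ the displacement is $x_{\pi_iz}-x_z$. If $hr=\rho$ we call the edge *long*, and its displacement is $\rho$ times a basis vector of $\ell^p_{kN}$ reserved for that edge. In both cases the displacement has norm at most $h(2+r)$.

Paths may traverse edges in either direction, and the displacement $\Xi$ of a path is the signed sum over its edges. A path from $z$ to $z'$ satisfies
$$|\Xi|\ge d_\rho(x_z,x_{z'}).\tag{16}$$
Indeed, if the net number of traversals of some long edge is nonzero then $|\Xi|\ge\rho$. Otherwise $\Xi=x_{z'}-x_z$.

Subdivide each edge with $r>1$ into $\lceil r\rceil$ edges of the same color, sharing its displacement equally. At each new vertex attach a closed edge of displacement zero in each of the other colors. Let $Z$ be the resulting vertex set. Following the edges of color $i$ defines a permutation $T_i$ of $Z$. Let $\xi_i(z)$ be the displacement of the edge of color $i$ which leaves $z$. Then $|\xi_i|\le3h$, and (16) still holds for paths between old vertices.

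*Step 3: the system.* Define $f:Z\to\mathbf R^m$ componentwise by
$$f^j(z)=\inf\big(g^j(x_{z'})+2L|\Xi|\big),$$
where the infimum is over all paths from old vertices $z'$ to $z$. By (16), $f(z)=g(x_z)$ at old vertices. Concatenating paths shows that $|f(z)-f(z')|\le2\sqrt mL|\Xi|$ for every path from any vertex $z$ to any vertex $z'$. Put
$$A_i=\frac{f\circ T_i-f}{h},\qquad P_i=\frac{2\sqrt mL}{\kappa}\Big(\frac{\xi_i}{h}-b_i\Big).$$
This system is exact. Along a loop the vectors $b_i$ cancel, so $|I_wA|\le\kappa|I_wP|$ pointwise. Hence the system is $\kappa$-admissible.

Everywhere on $Z$ we have $|A_i|\le C$ and $|P_i|\le C'$. The new vertices and the initial vertices of subdivided edges make up a fraction at most $6k\epsilon$ of $Z$. At every other vertex $r(z,i)\le1$ for all $i$, and
$$|P_i(z)|\le C'r(z,i),\qquad|A_i(z)-F_i(x_z)|\le Cr(z,i)+o(1),\qquad|x_{T_iz}-x_z|\le3h.$$

Regard $F$ as a function on $Z$ which vanishes at the new vertices. Since $r^2\le r$ when $r\le1$, and since $Dg$ is Lipschitz, we get
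$$\|P\|^2\le C'\epsilon,\qquad\|A-F\|^2+\|F\circ T_i-F\|^2\le C\epsilon+o(1).$$
Thus $\|u\|^2\le C+C'\epsilon$ and $\omega^2\le C'\epsilon+o(1)$. Moreover
$$\mathbf E\,Q(A)\le\int Q(\delta g)\,d\mu_S+C\sqrt\epsilon+o(1).$$
Apply Theorem 5 and let $h\to0$. The result is
$$Q(0)\le\int Q(\delta g)\,d\mu_S+C\eta'+C'\sqrt\epsilon.$$
The constants do not depend on $S$, $\rho$ or $g$. Choose first $\eta'$ and then $\epsilon$ small. ∎

**Theorem 8.** *Let $\mu$ be a $\sigma$-finite Borel measure on $L^p[0,1]$, $1<p\le2$, with support $M$. Let $\delta_1,\dots,\delta_k\in\mathcal X(M)$ and let $Q:\mathbf R^{m\times k}\to\mathbf R$ be quasiconvex. If $f_n\to f$ weak\* in $\mathrm{Lip}(M)^m$, then*
$$\liminf_n\int\phi\,Q(\delta_1f_n,\dots,\delta_kf_n)\,d\mu\ge\int\phi\,Q(\delta_1f,\dots,\delta_kf)\,d\mu$$
*for every nonnegative $\phi\in L^1(\mu)$. In particular, when $m=k$, $\det(\delta_jf_n^i)\to\det(\delta_jf^i)$ weak\* in $L^\infty(M)$.*

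*Proof.* After rescaling the variable of $Q$ we may assume $\|\delta_i\|\le1$. By passing to subsequences, it suffices to show that $q\ge Q(\delta f)$ almost everywhere whenever $Q(\delta f_n)\to q$ weak\*.

Suppose instead that $q\le Q(\delta f)-5\eta$ on a set $S_0$ of positive measure, where $\eta>0$. Let $(b_1,\dots,b_k,B)$ belong to the essential range of $(\tau_1,\dots,\tau_k,\delta f)$ on $S_0$. Put $g_n=f_n-f$, and let $R$ be a bound for $|\delta g_n|$. Apply Lemma 6 to $Q(B+\cdot)$ to obtain $\tilde Q$. Then apply Lemma 7 to $\tilde Q$ to obtain $\epsilon$.

Choose a compact set $S\subset S_0$ of positive measure on which $|\tau_i-b_i|\le\epsilon$, and on which $\delta f$ is so close to $B$ that
$$|Q(\delta f+H)-Q(B+H)|\le\eta\qquad\text{for all }|H|\le R.$$
Then
$$\int q\,d\mu_S\ge\liminf_n\int\tilde Q(\delta g_n)\,d\mu_S-\eta\ge Q(B)-3\eta\ge\int Q(\delta f)\,d\mu_S-4\eta.$$
This contradicts the choice of $S_0$.

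The last assertion holds because both $\det$ and $-\det$ are quasiconvex. ∎

Derivations restrict to subsets ([22], Theorem 29) and are unaffected by a bi-Lipschitz change of metric. So Theorem 8 also holds for any metric measure space which is covered, up to a null set, by countably many compact sets that embed bi-Lipschitzly in such spaces $L^p$.

## 4. Forms of higher degree.

### A. The universal property

We use the abelian W\*-modules of [22]. By Theorem 7 of that paper, they are exactly the module duals $E_0'$ of Banach modules $E_0$ over $L^\infty(M)$.

**Definition 9.** Let $\Omega^k(M)$ be the module of bounded alternating $L^\infty(M)$-multilinear maps from $\mathcal X(M)^k$ into $L^\infty(M)$. On bounded sets its weak\* topology is that of pointwise weak\* convergence. Define
$$d^k:\mathrm{Lip}(M)^k\to\Omega^k(M),\qquad d^k(f_1,\dots,f_k)=df_1\wedge\dots\wedge df_k.$$
A *metric $k$-derivation* is a bounded alternating $k$-linear map from $\mathrm{Lip}(M)^k$ into an abelian W\*-module which is a derivation in each variable and is jointly weak\*-continuous on bounded sets. ∎

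For $k=1$ these are Weaver's $\Omega(M)$, $d$ and metric derivations.

We recall the description of $\mathcal X(M)$ for a finite measure on $\mathbf R^n$. Every Lipschitz function $f$ has a differential $d_Vf(x)$ along the subspace $V(\mu,x)$ at almost every $x$ [4]. The elements of $\mathcal X(M)$ are exactly the maps $f\mapsto d_Vf(\tau)$, where $\tau$ is a bounded Borel section of $V(\mu,\cdot)$ (see the main theorem of [2]). Let $\partial_i$ be the derivation which corresponds to the orthogonal projection of $e_i$ onto $V(\mu,\cdot)$. Then
$$\delta=\sum_i\delta(x_i)\,\partial_i\qquad\text{for every }\delta\in\mathcal X(M).\tag{17}$$

**Theorem 10.** *Let $M$ be as in Theorem 8. Then $d^k$ is a metric $k$-derivation for every $k$.*

*If $M\subset\mathbf R^n$ then $d^k$ is universal in the following sense. Let $\Psi$ be a bounded alternating $k$-linear map from $\mathrm{Lip}(M)^k$ into an abelian W\*-module $E$, and suppose it is a metric derivation in each variable separately. Then $\Psi=T\circ d^k$ for a unique bounded weak\*-continuous module map $T:\Omega^k(M)\to E$. In particular, $\Psi$ is jointly weak\*-continuous on bounded sets.*

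*Proof.* The algebraic properties of $d^k$ are clear. Bounded subsets of $\mathrm{Lip}(M)$ are weak\* metrizable because $M$ is separable. So continuity follows from Theorem 8.

Now let $M\subset\mathbf R^n$, and suppose first that $E=L^\infty(M)$. By locality the coordinate functions may be used as arguments of $\Psi$. Applying (17) in each variable gives
$$\Psi(f_1,\dots,f_k)=\sum_I\det(\partial_{i_a}f_b)\,\Psi_I,\qquad\Psi_I=\Psi(x_{i_1},\dots,x_{i_k}),$$
where $I=(i_1<\dots<i_k)$ and $\|\Psi_I\|\le\|\Psi\|$.

For general $E=E_0'$, apply this to the pairing of $\Psi$ with each element of $E_0$. We obtain the same formula with elements $\Psi_I\in E$. So
$$T\alpha=\sum_I\alpha(\partial_{i_1},\dots,\partial_{i_k})\,\Psi_I$$
has the required properties.

By (17), every $\alpha\in\Omega^k(M)$ equals $\sum_I\alpha(\partial_{i_1},\dots,\partial_{i_k})\,dx_I$. On bounded sets $dx_I$ agrees with a form in the range of $d^k$. This gives uniqueness. ∎

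The second part does not extend as stated to Hilbert space. On the Hilbert cube of [22], Theorem 44, with $p=2$, the map
$$\Psi(f,g)=\sum_j(\partial_{2j-1}f\,\partial_{2j}g-\partial_{2j}f\,\partial_{2j-1}g)$$
is a metric derivation in each variable. But $\Psi(x_{2j-1},x_{2j})=1$, although $x_j\to0$ weak\*.

Weaver also asked whether $d$ extends to an operator on the whole exterior algebra. It does not, even in the plane. By Alberti's Lusin theorem [1] there is a $C^1$ function $g$ with $dg=x\,dy$ on a compact set $M$ of positive area. In $\Omega(M)$ we then have $x\,dy-dg=0$, while $dx\wedge dy\ne0$. This is why we formulate the extension in terms of $d^k$.

### B. Metric currents

A *metric $k$-current* on $\mathbf R^n$ [6] is a multilinear functional $T(f,\pi_1,\dots,\pi_k)$ of Lipschitz functions, with $f$ bounded, which satisfies three axioms.

(i). It vanishes if some $\pi_i$ is constant on a neighborhood of $\{f\ne0\}$.

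(ii). It is bounded by $\prod L(\pi_i)\int|f|\,d\lambda$ for some finite measure $\lambda$.

(iii). It is continuous under simultaneous pointwise convergence of the $\pi_i$ with bounded Lipschitz numbers.

A compactly supported metric current induces a classical current, which takes the value $T(f,x_{i_1},\dots,x_{i_k})$ on $f\,dx_I$.

**Theorem 11.** *Let $n\ge2$ and $1\le k\le n$. Let $\mu$ be a finite measure on $\mathbf R^n$ with compact support and let $\tau\in L^1(\mu;\Lambda_k\mathbf R^n)$. The following are equivalent:*

*(a). the classical current $\tau\mu$ is induced by a compactly supported metric current;*

*(b). for every multi-index $I$ of length $k-1$, the contraction of $\tau\mu$ with $dx_I$ is a flat 1-chain;*

*(c). $\tau(x)\in\Lambda_kV(\mu,x)$ for almost every $x$.*

*Proof.* The implications from (a) to (b) and from (b) to (c) are known. The contractions of a metric current are metric 1-currents, and these are flat [21]. A 1-current $v\mu$ of finite mass is flat if and only if $v\in V(\mu,\cdot)$ almost everywhere ([5], Theorem 1.2). Finally, a $k$-vector lies in $\Lambda_kV$ if and only if all of its contractions with $(k-1)$-covectors lie in $V$.

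Assume (c) and define
$$T(f,\pi_1,\dots,\pi_k)=\int f\,\langle\tau,d_V\pi_1\wedge\dots\wedge d_V\pi_k\rangle\,d\mu.$$
This functional satisfies (i) and (ii), and it induces $\tau\mu$. Write $\tau=\sum\tau_Ie_I$. Since $\tau$ is fixed by the $k$th exterior power of the orthogonal projection onto $V$,
$$T(f,\pi_1,\dots,\pi_k)=\sum_I\int f\,\tau_I\det(\partial_{i_a}\pi_b)\,d\mu.$$
So (iii) follows from Theorem 8. ∎

It follows that $\mu$ has the same null sets as the mass measure of some metric $k$-current if and only if $\dim V(\mu,x)\ge k$ almost everywhere. The necessity of this condition is due to Schioppa [21]. It also follows that the continuity axiom for the non-flat current of [3] is already implied by its tangency to the decomposability bundle.

## 5. A counterexample for $p>2$.

Uniform convexity of the ambient space is not enough for Theorem 8.

**Theorem 12.** *Let $2<p<\infty$. There exist a probability measure $\mu$ on $\ell^p$ with compact support $M$, derivations $\delta_1,\delta_2\in\mathcal X(M)$, and sequences $f_N,g_N\to0$ weak\* in $\mathrm{Lip}(M)$ such that for all large $N$,*
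$$\int(\delta_1g_N\,\delta_2f_N-\delta_2g_N\,\delta_1f_N)\,d\mu\ge1/4.$$

*Proof. Step 1: the measure.* Let $\epsilon_j=j^{-1/2}$, so that $(\epsilon_j)$ belongs to $\ell^p$ but not to $\ell^2$. Let $n_j=2^{2^j}$ and $s_j(x)=(-1)^{\lfloor n_jx\rfloor}$. Let $q_j$ be the map of $\mathbf T=\mathbf R/2\pi\mathbf Z$ which rounds down to a multiple of $2\pi/n_j$.

Give $[0,1]^2\times\mathbf T^{\mathbf N}$ the product probability measure $\mathbf P$, with expectation $\mathbf E$ and coordinates $(x,y,(\theta_j))$. Put
$$\zeta_j=\theta_j-\epsilon_jn_js_j(x)y,\qquad\alpha_j=\epsilon_jn_js_j(x)y+q_j(\zeta_j),$$
$$\Theta=\big(x,\;y,\;(n_j^{-1}\cos\alpha_j,\;n_j^{-1}\sin\alpha_j)_{j\ge1}\big)\in\ell^p.$$
Let $\mu$ be the distribution of $\Theta$. Its support $M$ is compact.

*Step 2: the derivations.* The change of variables from $(x,y,\theta)$ to $(x,y,\zeta)$ preserves $\mathbf P$. For fixed $x$ and $\zeta$, the curve $y\mapsto\Theta$ is Lipschitz with constant at most $1+2\|(\epsilon_j)\|_p$. Let $\partial_y$ be differentiation along these curves, and put
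$$\delta_2f=\mathbf E\big(\partial_y(f\circ\Theta)\mid\Theta\big).$$
Then $\delta_2\in\mathcal X(M)$.

Now fix $y$ and $\theta$. The angle $\alpha_j$ is a step function of $x$ with at most $n_j$ jumps, and it stays within $2\pi/n_j$ of $\theta_j$. So the curve $x\mapsto\Theta$ is the sum of $xe_1$ and a series of step functions with summable variations. Almost every such curve lies in $M$ for $0\le x<1$, as do its one-sided limits.

For $f\in\mathrm{Lip}(M)$, the distributional derivative of $f\circ\Theta$ in $x$ is therefore dominated by $L(f)$ times the sum of Lebesgue measure and a finite atomic measure. Let $\partial_x(f\circ\Theta)$ be the density of its absolutely continuous part, which is the pointwise derivative almost everywhere. Put
$$\delta_1f=\mathbf E\big(\partial_x(f\circ\Theta)\mid\Theta\big).$$
This is a bounded derivation. If $f_n\to0$ weak\*, then the distributional derivatives tend to zero. Their atomic parts tend to zero in norm, by dominated convergence. So the densities tend to zero weak\*, and $\delta_1\in\mathcal X(M)$.

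*Step 3: the test functions.* Given $N$, choose $N'\ge N$ with $1\le\sum_{j=N}^{N'}\epsilon_j^2\le2$. Below, $j$ and $l$ range from $N$ to $N'$, and $C$ depends only on $p$. Let $t_j(x)=\int_0^xs_j$, so that $0\le t_j\le1/n_j$. Put
$$f=\sum_jn_j^{-1}\sin\alpha_j,\qquad g=\sum_j\epsilon_jt_j(x)\cos\alpha_j,\qquad S_l=\sum_{j\le l}\epsilon_js_j(x)\cos\alpha_j.$$
These are functions of $\Theta$, and $|f|,|g|\le2/n_N$. Almost everywhere,
$$\partial_xf=0,\qquad\partial_yf=\partial_xg=S_{N'}.$$
Given $(x,y)$, the variables $\cos\alpha_j$ are independent with mean zero and variance $1/2$. So $\mathbf E\,S_{N'}^2\ge1/2$, and $\mathbf E\max_lS_l^4\le C$ by Doob's inequality.

For $\lambda\ge1$ let $G$ be the event that $\max_l|S_l|\le\lambda$ and $\mathrm{dist}(x,n_j^{-1}\mathbf Z)>n_j^{-2}$ for all $j$. It is determined by $\Theta$, and
$$\mathbf P(G^c)\le C\lambda^{-4}+4/n_N.$$

We claim that $f$ and $g$ are $C\lambda$-Lipschitz on $\Theta(G)$. Take two points of this set at distance $\rho>0$, and mark the second with primes.

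Suppose first that $n_j^2\rho\le1$. Then $s_j$ is constant between $x$ and $x'$. The angles $\alpha_j$ and $\alpha_j'$ are within $3n_j\rho$ of each other. So $q_j(\zeta_j)$ and $q_j(\zeta_j')$ are within $4n_j\rho<2\pi/n_j$ of each other, and hence they are equal. Thus
$$\alpha_j'-\alpha_j=\epsilon_jn_js_j(x)(y'-y).$$
The $j$th terms of $f$ and $g$ therefore change by, respectively,
$$\epsilon_js_j\cos\alpha_j\,(y'-y)+O(\rho/n_j)\qquad\text{and}\qquad\epsilon_js_j\cos\alpha_j\,(x'-x)+O(\epsilon_j^2\rho).$$
These indices form an initial segment, so together they contribute at most $(\lambda+C)\rho$.

Let $j_0$ be the first index, if any, with $n_{j_0}^2\rho>1$. Its term changes by at most $2\rho$. All later terms together change by at most $4/n_{j_0+1}=4/n_{j_0}^2<4\rho$. This proves the claim.

Extend $f$ and $g$ from $\Theta(G)$ to functions $f_N$ and $g_N$ with the same bounds on their Lipschitz numbers and sup norms. Almost everywhere on $G$, their derivatives along the two families of curves agree with those of $f$ and $g$. So the integral in the theorem is at least
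$$\mathbf E(S_{N'}^21_G)-C\lambda^2\mathbf P(G^c)\ge\tfrac12-C\,\mathbf P(G^c)^{1/2}-C\lambda^2\mathbf P(G^c).$$
For a large fixed $\lambda$ this exceeds $1/4$ for all large $N$. ∎

Since $\ell^p$ embeds isometrically in $L^p$, for $1<p<\infty$ the exterior products are jointly continuous for every measure on $L^p$ if and only if $p\le2$. We have not settled the case $p=1$. Nor have we shown that Theorem 8 holds in every Banach space which satisfies an inequality of the form (1). In section 2, the only other property of $L^p$ that we used is the existence of the auxiliary norm.

## References

[1] G. Alberti, A Lusin type theorem for gradients, *J. Funct. Anal.* **100** (1991), 110–118.

[2] G. Alberti, D. Bate and A. Marchese, On the closability of differential operators, *J. Funct. Anal.* **289** (2025), 111029.

[3] G. Alberti, M. Bellettini, A. Marchese and J. Takáč, Non-flat metric currents in Euclidean spaces, arXiv:2612.13549.

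[4] G. Alberti and A. Marchese, On the differentiability of Lipschitz functions with respect to measures in the Euclidean space, *Geom. Funct. Anal.* **26** (2016), 1–66.

[5] ———, On the structure of flat chains with finite mass, arXiv:2311.06099.

[6] L. Ambrosio and B. Kirchheim, Currents in metric spaces, *Acta Math.* **185** (2000), 1–80.

[7] A. Arroyo-Rabasa and G. Bouchitté, Structural properties of one-dimensional metric currents: SBV-representations, connectedness and the flat chain conjecture, arXiv:2508.08212.

[8] T. Austin, A. Naor and R. Tessera, Sharp quantitative nonembeddability of the Heisenberg group into superreflexive Banach spaces, *Groups Geom. Dyn.* **7** (2013), 497–522.

[9] J. M. Ball, B. Kirchheim and J. Kristensen, Regularity of quasiconvex envelopes, *Calc. Var. Partial Differential Equations* **11** (2000), 333–359.

[10] K. Ball, E. A. Carlen and E. H. Lieb, Sharp uniform convexity and smoothness inequalities for trace norms, *Invent. Math.* **115** (1994), 463–482.

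[11] D. Bate, E. Caputo, J. Takáč, P. Valentine and P. Wald, Structure of metric 1-currents: approximation by normal currents and representation results, arXiv:2508.08017.

[12] P. Bouafia and T. De Pauw, Nuclear currents: a characterization of flat chains among metric currents via projective tensor products of Lipschitz-free spaces, arXiv:2612.17258.

[13] B. Dacorogna, *Direct Methods in the Calculus of Variations* (second edition), Springer (2008).

[14] G. De Philippis and F. Rindler, On the structure of $\mathcal A$-free measures and applications, *Ann. of Math.* **184** (2016), 1017–1039.

[15] L. Diening and F. Ettwein, Fractional estimates for non-differentiable elliptic systems with general growth, *Forum Math.* **20** (2008), 523–556.

[16] S. Heinrich, Ultraproducts in Banach space theory, *J. Reine Angew. Math.* **313** (1980), 72–104.

[17] A. Marchese and A. Merlo, A simple proof of the 1-dimensional flat chain conjecture, *Adv. Calc. Var.* (2025), doi:10.1515/acv-2025-0025.

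[18] C. B. Morrey, Quasi-convexity and the lower semicontinuity of multiple integrals, *Pacific J. Math.* **2** (1952), 25–53.

[19] S. Müller, A sharp version of Zhang's theorem on truncating sequences of gradients, *Trans. Amer. Math. Soc.* **351** (1999), 4585–4597.

[20] G. Pisier, Martingales with values in uniformly convex spaces, *Israel J. Math.* **20** (1975), 326–350.

[21] A. Schioppa, Metric currents and Alberti representations, *J. Funct. Anal.* **271** (2016), 3007–3081.

[22] N. Weaver, Lipschitz algebras and derivations II: exterior differentiation, *J. Funct. Anal.* **178** (2000), 64–112. Numbered results refer to the 1998 arXiv version.

[23] M. Williams, Metric currents, differentiable structures, and Carnot groups, *Ann. Sc. Norm. Super. Pisa Cl. Sci.* (5) **11** (2012), 259–302.
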